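\documentclass[11pt]{amsart}
\usepackage{amsthm,amssymb,mathtools}
\usepackage[T1]{fontenc}
\usepackage{fullpage}

\newtheorem{mainthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\wt}{\widetilde}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Rigidity of the speed of finite energy blow-up for the self-dual Chern--Simons--Schr\"odinger equation in the equivariant case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study finite energy $m$-equivariant solutions of the self-dual Chern--Simons--Schr\"odinger equation, for $m\ge1$.
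A solution which blows up at a finite time $T_+$ is known to concentrate one soliton, at a scale $\lambda(t)\lesssim T_+-t$. A matching lower bound was available for $H^3$ data.
We prove that for every $H^1$ blow-up solution $\lambda(t)/(T_+-t)$ has a positive limit and the phase of the soliton converges. Thus there are no exotic blow-up rates in the energy space.
As a consequence, every global solution of finite energy and variance is asymptotically a free wave plus at most one fixed soliton.
We also show that any small $H^1$ perturbation of any blow-up solution either blows up nearby or bounces back, its phase turning by $\pm(m+1)\pi$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting of the problem}
Fix an integer $m\ge1$. The Chern--Simons--Schr\"odinger system of Jackiw and Pi \cite{JP} couples a planar Schr\"odinger field to a gauge field. At the self-dual coupling, in the Coulomb gauge and for fields $u(t,r)e^{im\theta}$, it reads
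\begin{equation}\label{eq:css}\tag{CSS}
i\partial_tu+\Delta u-\frac{(m+A_\theta)^2}{r^2}u-A_tu+|u|^2u=0,
\end{equation}
where $\Delta=\partial_r^2+r^{-1}\partial_r$ and
\[
A_\theta=-\frac12\int_0^r|u|^2\rho\ud\rho,\qquad A_t=-\int_r^\infty(m+A_\theta)|u|^2\frac{\ud\rho}{\rho}.
\]
We write $\|\cdot\|$ for the norm of $L^2:=L^2((0,\infty),r\ud r)$ and set
\[
\|f\|_\cH^2:=\|\partial_rf\|^2+\|f/r\|^2,\qquad H^1_m:=L^2\cap\cH .
\]
Equation \eqref{eq:css} is locally well-posed in $H^1_m$ and higher Sobolev regularity persists, see \cite{BBS,Huh,LS,KK1}. If the maximal time of existence $T_+$ is finite, then $\|u(t)\|_\cH\to\infty$ as $t\to T_+$. The \emph{mass} and the \emph{energy}
\[
M(u):=\|u\|^2,\qquad E(u):=\frac12\Big\|\partial_ru-\frac{m+A_\theta}{r}u\Big\|^2
\]
are conserved.

The equation is invariant under phase rotations and under the $L^2$-critical scaling, for which we write $f_\lambda(r):=\lambda^{-1}f(r/\lambda)$. It is also invariant under the \emph{pseudoconformal transformation}
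\begin{equation}\label{eq:pc}
u\ \longmapsto\ \frac1{|t|}e^{ir^2/(4t)}u\Big(-\frac1t,\frac r{|t|}\Big),\qquad t<0 .
\end{equation}
Both the flow and \eqref{eq:pc} preserve the class $H^{1,1}_m:=\{f\in H^1_m: rf\in L^2\}$.

The nonzero states of zero energy are the static solutions $e^{i\gamma}Q_\lambda$, where
\[
Q(r):=\sqrt8\,(m+1)\frac{r^m}{1+r^{2m+2}} .
\]
The image of $Q$ under \eqref{eq:pc} is the solution $S(t)=e^{ir^2/(4t)}Q_{|t|}$, which blows up at $t=0$. The law $\lambda(t)\sim T_+-t$ is therefore called \emph{pseudoconformal}. Kim, Kwon and Oh showed that blow-up always occurs by concentration of one soliton, whatever the mass.

\begin{theorem*}[\cite{KKO}]
Let $m\ge1$.
\begin{itemize}
\item[(i)] For every $L>0$ there exist $R,C>0$ with the following property. If $u_0\in H^1_m$, $M(u_0)+E(u_0)<L$ and $\|u_0\|_\cH>R$, then $\|u_0-e^{i\gamma}Q_\lambda\|_\cH\le C$ for some $\lambda>0$ and $\gamma\in\bR$.
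\item[(ii)] If an $H^1_m$ solution blows up at $T_+<\infty$, then there exist $u^*\in L^2$, $\lambda(t)$ and $\gamma(t)$ such that
\[
\lim_{t\to T_+}\|u(t)-e^{i\gamma(t)}Q_{\lambda(t)}-u^*\|=0,\qquad \lambda(t)\lesssim T_+-t .
\]
\end{itemize}
\end{theorem*}

Part (ii) is contained in the main theorem of \cite{KKO}. Part (i) is the decomposition, with the nonlinear coercivity of the energy, on which its proof rests. The function $u^*$ is the \emph{asymptotic profile}.

This theorem allows arbitrarily fast concentration. Kim \cite{Kim} proved that the speed is pseudoconformal if the initial data belong to $H^3$. In the energy space, as far as we know, no lower bound on $\lambda(t)$ has been obtained, and it has remained open whether rough data can produce other speeds, as they do for several related equations.

\subsection{Statement of the results}
We show that they cannot.

\begin{mainthm}\label{thm:speed}
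Let $m\ge1$ and let $u$ be an $H^1_m$ solution of \eqref{eq:css} with $T_+<\infty$. There exist $\ell>0$, $\gamma^*\in\bR$ and $C^1$ functions $\lambda(t)$, $\gamma(t)$ such that, as $t\to T_+$, the norm $\|u(t)-e^{i\gamma(t)}Q_{\lambda(t)}\|_\cH$ stays bounded and
\begin{equation}\label{eq:speed}
\lambda(t)=\ell\,(T_+-t)\big(1+O(\sqrt{T_+-t})\big),\qquad \gamma(t)=\gamma^*+O(\sqrt{T_+-t}).
\end{equation}
Moreover,
\begin{equation}\label{eq:limit}
\lim_{t\to T_+}\|u(t)-e^{i\gamma^*}Q_{\ell(T_+-t)}-u^*\|=0,\qquad \lim_{t\to T_+}(T_+-t)\|\partial_ru(t)\|=\frac{\|Q'\|}{\ell}.
\end{equation}
\end{mainthm}

\begin{remark}
The proof gives $\ell^2\le 8E(u)/\|rQ\|^2$, with equality for $S$.
\end{remark}

\begin{remark}
The condition $m\ge1$ is necessary. For $m=0$ the speed $(T_+-t)|\log(T_+-t)|^{-2}$ occurs \cite{KKO1}, and so does a continuum of other speeds \cite{KKO3}.
\end{remark}

\begin{remark}
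For $H^3$ data, \cite{Kim} also describes the singular part of $u^*$. We obtain no such description. Our argument is independent of \cite{Kim} and uses no norm above the energy.
\end{remark}

By \cite{KKO}, a global $H^{1,1}_m$ solution either scatters or decouples into a free wave and a soliton with time-dependent parameters. The scale was only known to be bounded from above, unless one assumes three derivatives and three weights \cite{Kim}. We prove that the parameters can be taken constant. Put $\Delta_m:=\Delta-m^2/r^2$.

\begin{mainthm}\label{thm:global}
Let $m\ge1$ and let $u$ be an $H^{1,1}_m$ solution of \eqref{eq:css} with $T_+=\infty$. There exist $u_+\in L^2$, $\iota\in\{0,1\}$, $\lambda_\infty>0$ and $\gamma_\infty\in\bR$ such that
\[
\lim_{t\to\infty}\|u(t)-\iota e^{i\gamma_\infty}Q_{\lambda_\infty}-e^{it\Delta_m}u_+\|=0 .
\]
\end{mainthm}

Kim and Kwon \cite{KK1} constructed one-parameter families of solutions which approach a blow-up solution, stop concentrating, and expand again after a sudden turn of the phase by $(m+1)\pi$. They called this \emph{rotational instability}. Our last result says that a small perturbation has no other way of avoiding the singularity.

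\begin{mainthm}\label{thm:bounce}
Let $u$, $\ell$ and $\gamma^*$ be as in Theorem~\ref{thm:speed}, with $u$ defined on $[0,T_+)$. There is $C>0$ such that for every sufficiently small $\delta>0$ the following holds. If $v$ is a solution with $v(0)$ close enough to $u(0)$ in $H^1_m$, then one of two cases occurs.
\begin{itemize}
\item[(a)] The solution $v$ blows up at a time $T_v$ with $|T_v-T_+|\le C\delta^{3/2}$, and its constants in Theorem~\ref{thm:speed} satisfy $|\ell_v-\ell|+|e^{i\gamma_v^*}-e^{i\gamma^*}|\le C\sqrt\delta$.
\item[(b)] The solution $v$ exists on $[0,T_++\delta]$. For $|t-T_+|\le\delta$ we have $\|v(t)-e^{i\gamma_v(t)}Q_{\lambda_v(t)}\|_\cH\le C$, with continuous $\lambda_v$ and $\gamma_v$ such that, for one choice of the sign,
\[
\big|\lambda_v(t)-\ell|t-T_+|\big|\le C\delta^{3/2},\qquad
\big|\gamma_v(T_++\delta)-\gamma_v(T_+-\delta)\pm(m+1)\pi\big|\le C\sqrt\delta .
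\]
\end{itemize}
\end{mainthm}

\begin{remark}
We do not prove that case (b) occurs near every blow-up solution.
\end{remark}

\subsection{Related results}
A related argument is due to Jendrej \cite{J}. For the energy-critical wave equation he used conservation of energy and coercivity to bound $|\lambda'|^2$ by the interaction of the bubble with the rest of the solution. Integrating this inequality restricts the speed, and it excludes blow-up if the interaction has the wrong sign. Jendrej, Yin and Zhao \cite{JYZ} have since excluded blow-up with smooth radiation for equivariant wave maps of degree at least two. Both works assume that the asymptotic profile is regular.

When the profile is rough, one often finds a continuum of speeds. This was discovered by Krieger, Schlag and Tataru \cite{KST} for wave maps. See Martel and Pilod \cite{MP} for the critical generalized KdV equation. For the mass-critical Schr\"odinger equation near the ground state, Rapha\"el \cite{R} proved that outside the log-log regime the concentration is at least as fast as the pseudoconformal one. Theorem~\ref{thm:speed} turns the corresponding inequality for \eqref{eq:css} into an equivalence.

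For \eqref{eq:css}, Liu and Smith \cite{LS} proved scattering below the mass of $Q$. Pseudoconformal blow-up solutions other than $S$ were constructed in \cite{KK1,KK2}.

Several tools below come from earlier work. The equation for the covariant derivative of $u$ is taken from \cite{KK2,KKO1}. The formal law $z'=-z^2$ is the modulation system of \cite{KK1} in other variables. The repulsivity of the conjugate linearized operator was exploited by Rodnianski and Sterbenz \cite{RS} for wave maps, and by Gustafson, Nakanishi and Tsai \cite{GNT} for Schr\"odinger maps, where it is combined with smoothing estimates in the sense of Kato \cite{Kato}.

\subsection{Outline of the proof}
Here is the argument in a simplified form. The energy is $\frac12\|\psi\|^2$, where $\psi$ is the covariant derivative of $u$. The function $\psi$ solves a linear Schr\"odinger equation whose principal operator has, at each time, an exact normalized zero mode $J$ living at the scale $\lambda$. Writing $\psi=\beta J+\psi^\perp$, we get
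\[
2E=|\beta|^2+\|\psi^\perp\|^2 .
\]
Thus $\frac12|\beta|^2$ is the kinetic energy of the bubble. Let $h\simeq1+\|\psi^\perp/(r+\lambda)\|$ measure the radiation seen by the bubble.

\paragraph{Step 1.} The speed is controlled by the kinetic energy: $|\lambda'|\lesssim|\beta|+\lambda h$.

\paragraph{Step 2.} The bubble exchanges energy with the radiation at the rate $\big||\beta|'\big|\lesssim|\beta|h+\lambda h^2$. Since $J$ is an exact zero mode, there is no term of size $h$ alone.

\paragraph{Step 3.} Suppose that $h$ is square integrable up to $T_+$. If $\beta(t)\to0$, Gronwall's inequality, applied backwards from $T_+$ to $|\beta|+\lambda$, gives $\lambda\equiv0$. The interaction is then too weak to bring the scale to zero. So the bubble must reach the singularity with positive kinetic energy.

\medskip
In \cite{J} the interaction is estimated pointwise in time, using the regularity of the profile. Here we use a local smoothing estimate at the level of the energy. It bounds $\int h^2\ud t$ only over intervals on which $\lambda$ changes by a bounded factor. To pass from one scale to all scales, we show that the complex parameter $\lambda e^{i\gamma/(m+1)}$ moves almost uniformly along a straight line. The lengths of these intervals then decay geometrically, and the errors can be summed.

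\subsection{Notation}
We put $k:=m+1\ge2$, $\Lambda:=1+r\partial_r$ and $\la f,g\ra:=\int_0^\infty f\bar g\,r\ud r$. The operator $\Lambda$ is skew-adjoint. The space $C_c^\infty(0,\infty)$ is dense in $\cH$, and $\|f\|_{L^\infty}\lesssim\|f\|_\cH$. The dual of $\cH$ is $\cH^*$. When a scale $\lambda$ is given, $y:=r/\lambda$.

We fix $L>0$ and consider solutions with $M+E<L$. Unless stated otherwise, the constants in $\lesssim$, $\simeq$ and $O(\cdot)$ depend only on $m$ and $L$.

\section{The proofs}

\subsection{Properties of the linearized operator}
Let
\[
\alpha_Q(r):=k\,\frac{1-r^{2k}}{1+r^{2k}},\qquad c_0:=\|rQ\|,\qquad\phi:=\frac{rQ}{c_0}.
\]
The constant $c_0$ is finite because $m\ge1$. As an exception to the rescaling convention, we write $\alpha_\lambda(r):=\alpha_Q(r/\lambda)$. Direct computation gives
\begin{equation}\label{eq:alg}
\Lambda Q=\alpha_QQ,\qquad -r\alpha_Q'=\tfrac12r^2Q^2=k^2-\alpha_Q^2,\qquad \int_r^\infty Q_\lambda^2\,\rho\ud\rho=2(\alpha_\lambda+k).
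\end{equation}
Since $\Lambda\phi=(1+\alpha_Q)\phi$ and $\la\Lambda\phi,\phi\ra=0$, we also have
\begin{equation}\label{eq:mean}
\la\alpha_Q\phi,\phi\ra=-1 .
\end{equation}
We will use the bounds
\begin{equation}\label{eq:decay}
Q_\lambda\lesssim\frac{\lambda^2r}{(r+\lambda)^4},\qquad\phi_\lambda\lesssim\frac{\lambda}{(r+\lambda)^2},\qquad
\Big\|\frac{\rho+\lambda}{\rho}Q_\lambda\Big\|_{L^2(\rho>r)}\lesssim(1+y)^{-2}.
\end{equation}

Define $A_\lambda:=\partial_r-\alpha_\lambda/r$, with adjoint $A_\lambda^*=-\partial_r-(\alpha_\lambda+1)/r$. The kernel of $A_\lambda$ is spanned by $\phi_\lambda$. By \eqref{eq:alg},
\[
H_\lambda:=A_\lambda^*A_\lambda=-\Delta+\frac{\alpha_\lambda^2}{r^2}-\frac12Q_\lambda^2,\qquad
\wt H_\lambda:=A_\lambda A_\lambda^*=-\Delta+\frac{k^2+1+2\alpha_\lambda}{r^2}.
\]
The function $k^2+1+2\alpha_\lambda$ decreases in $r$ from $(k+1)^2$ to $m^2\ge1$.

\begin{lemma}\label{lem:T}
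The operator $T_\lambda:=\wt H_\lambda^{-1}A_\lambda$ maps $L^2$ to $\cH$, and
\[
\|T_\lambda\psi\|_\cH+\|\lambda\partial_\lambda T_\lambda\psi\|_\cH\lesssim\|\psi\|,\qquad A_\lambda^*T_\lambda\psi=\psi-\la\psi,\phi_\lambda\ra\phi_\lambda .
\]
\end{lemma}

\begin{proof}
The formula for $\wt H_\lambda$ gives $\|A_\lambda^*g\|\simeq\|g\|_\cH$. Hence $\wt H_\lambda:\cH\to\cH^*$ is an isomorphism, uniformly in $\lambda$. The operator $A_\lambda^*\wt H_\lambda^{-1}A_\lambda$ is the orthogonal projection onto the range of $A_\lambda^*$, which is closed and equal to $\{\phi_\lambda\}^\perp$.

The function $\lambda\partial_\lambda\alpha_\lambda$ is uniformly bounded. So $\lambda\partial_\lambda A_\lambda:L^2\to\cH^*$ and $\lambda\partial_\lambda\wt H_\lambda:\cH\to\cH^*$ are uniformly bounded, and the estimate of $\partial_\lambda T_\lambda$ follows.
\end{proof}

The next estimate is proved in Appendix~\ref{sec:app}.

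\begin{proposition}\label{prop:smooth}
Let $I$ be a compact interval, $\lambda_0>0$, and let $\lambda:I\to[\lambda_0/2,2\lambda_0]$ be continuous. Suppose that $g\in C(I;\cH)$ and $G\in L^1(I;\cH)$ satisfy $i\partial_tg=\wt H_{\lambda(t)}g+G$. Then
\[
\Big\|\frac{A_{\lambda(t)}^*g}{r+\lambda(t)}\Big\|_{L^2(I;L^2)}\lesssim\|g\|_{L^\infty(I;\cH)}+\|G\|_{L^1(I;\cH)},
\]
with a constant depending only on $m$.
\end{proposition}

\subsection{Modulation}
To a solution $u$ we associate
\[
\alpha:=k-\frac12\int_0^r|u|^2\rho\ud\rho,\qquad D:=\partial_r-\frac{\alpha-1}{r},\qquad A:=\partial_r-\frac\alpha r,
\]
\[
\psi:=Du,\qquad\Phi:=\int_r^\infty\Re(\bar u\psi)\ud\rho .
\]
Thus $\alpha-1=m+A_\theta$, $D^*=-\partial_r-\alpha/r$, $|\alpha|\lesssim1$ and $\|\psi\|^2=2E\lesssim1$. For $u=Q_\lambda$ we have $\alpha=\alpha_\lambda$.

We derive all differential identities for smooth solutions. Their right-hand sides depend continuously on $u\in H^1_m$, with values in $\bC$, in $\cH+\cH^*$ or in distributions, as the case may be. They extend to $H^1_m$ solutions by approximation on compact time intervals.

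\begin{lemma}\label{lem:eqs}
There holds
\begin{equation}\label{eq:eqs}
i\partial_tu=D^*\psi+\Phi u,\qquad\partial_t\alpha=r\Im(\bar u\psi),\qquad i\partial_t\psi=(A^*A+\Phi)\psi,
\end{equation}
and $A^*A=-\Delta+\alpha^2/r^2-\frac12|u|^2$.
\end{lemma}

\begin{proof}
Since $\partial_r\alpha=-\frac12r|u|^2$, expanding the products gives the formula for $A^*A$, together with
\[
D^*D=-\Delta+\frac{(\alpha-1)^2}{r^2}-\frac12|u|^2,\qquad DD^*=A^*A+|u|^2 .
\]
Also $\Phi=A_t-\frac12|u|^2$, so the first equation is \eqref{eq:css}. Next,
\[
\partial_t\alpha=-\Im\int_0^r\bar u\,D^*\psi\,\rho\ud\rho=-\Im\Big(-r\bar u\psi+\int_0^r|\psi|^2\rho\ud\rho\Big)=r\Im(\bar u\psi).
\]
Finally,
\[
\partial_t\psi=D\partial_tu-\frac{\partial_t\alpha}{r}u=-i(DD^*+\Phi)\psi+i\Re(\bar u\psi)u-\Im(\bar u\psi)u,
\]
and the last two terms add up to $i|u|^2\psi$.
\end{proof}

Fix a nonzero function $Z\in C_c^\infty(0,1)$ with $Z\ge0$. The numbers $X:=\la\Lambda Q,Z\ra$ and $Y:=\la Q,Z\ra$ are positive. Let $R$ be large, depending on $m$ and $L$. We say that $u$ is \emph{concentrated} on an interval if $\|u(t)\|_\cH>R$ on it.

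\begin{lemma}\label{lem:mod}
If $u$ is concentrated on an interval, then there are $C^1$ functions $\lambda(t)>0$ and $\gamma(t)\in\bR$ on it such that $w:=u-e^{i\gamma}Q_\lambda$ satisfies
\begin{equation}\label{eq:w}
\la w,Z_\lambda\ra=0,\qquad\|w\|+\|w\|_\cH+\|w\|_{L^\infty}\lesssim1 .
\end{equation}
The pair $(\lambda,e^{i\gamma})$ is a continuous function of $u(t)\in H^1_m$, and $\|u\|_\cH=\|Q\|_\cH/\lambda+O(1)$.
\end{lemma}

\begin{proof}
Start from the parameters in part (i) of the theorem of \cite{KKO}. They satisfy $\lambda\lesssim1/R$. After undoing the scaling and the phase, $u$ is at distance $O(\lambda)$ from $Q$ in $\cH$.

The differential of $(\log\lambda,\gamma)\mapsto e^{-i\gamma}\la Q,Z_\lambda\ra$ at $(0,0)$ is $(a,b)\mapsto aX-ibY$, which is invertible from $\bR^2$ to $\bC$. By the implicit function theorem, a locally unique change of $\log\lambda$ and $\gamma$ of size $O(\lambda)$ achieves $e^{-i\gamma}\la u,Z_\lambda\ra=Y$. It moves $e^{i\gamma}Q_\lambda$ by $O(1)$ in $\cH$. This proves \eqref{eq:w}, the $L^2$ bound coming from the mass.

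Two decompositions satisfying \eqref{eq:w} have close parameters, so they coincide. This gives the continuity. The parameters are $C^1$ in time because $\la u(t),Z_\lambda\ra$ is $C^1$ in $(t,\lambda)$.
\end{proof}

From now on $u$ is concentrated. By increasing $R$ we can make $\lambda$ as small as we wish.

\begin{lemma}\label{lem:J}
There is a unique function $J>0$ with $AJ=0$ and $\|J\|=1$. It satisfies
\begin{equation}\label{eq:J}
\|J-\phi_\lambda\|\lesssim\lambda,\qquad J\lesssim\frac{\lambda(1+r)^{1/4}}{(r+\lambda)^2}.
\end{equation}
Moreover $A^*A+\Phi=H_\lambda+W$, and
\begin{equation}\label{eq:W}
|\alpha-\alpha_\lambda|\lesssim\frac{\lambda r^2}{(r+\lambda)^2}+\min(r^2,1),\qquad|\Phi|+|W|\lesssim1+\frac1{r+\lambda}.
\end{equation}
\end{lemma}

\begin{proof}
We have $\alpha-\alpha_\lambda=-a_1-a_2$, where
\[
a_1:=\int_0^rQ_\lambda\Re(e^{-i\gamma}w)\rho\ud\rho,\qquad a_2:=\frac12\int_0^r|w|^2\rho\ud\rho .
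\]
By \eqref{eq:decay} and \eqref{eq:w}, $|a_1|\lesssim\lambda r^2(r+\lambda)^{-2}$ and $0\le a_2\lesssim\min(r^2,1)$. This is the first bound in \eqref{eq:W}. Next,
\[
|\Phi(r)|\le\|u/\rho\|_{L^2(\rho>r)}\|\psi\|\lesssim1+(r+\lambda)^{-1}.
\]
The bound on $W=r^{-2}(\alpha^2-\alpha_\lambda^2)-\frac12(|u|^2-Q_\lambda^2)+\Phi$ follows, because $\big||u|^2-Q_\lambda^2\big|\lesssim Q_\lambda+1$.

Put $b_j:=\int_0^ra_j\,\rho^{-1}\ud\rho$. The kernel of $A$ is spanned by $J_0:=\phi_\lambda e^{-b_1-b_2}$. We have $|b_1|\lesssim\lambda\log(1+y)$, so for small $\lambda$
\[
e^{|b_1|}\le\lambda^{-C\lambda}(1+r)^{C\lambda}\lesssim(1+r)^{1/4},\qquad|e^{-b_1}-1|\lesssim\lambda(1+y)^{1/2}.
\]
Also $0\le1-e^{-b_2}\lesssim\min(r^2,1)$. Hence $J_0$ obeys the pointwise bound in \eqref{eq:J}, and by \eqref{eq:decay}
\[
\|J_0-\phi_\lambda\|\lesssim\lambda\|(1+r)^{1/2}\phi\|+\|\min(r^2,1)\phi_\lambda\|\lesssim\lambda .
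\]
Take $J:=J_0/\|J_0\|$.
\end{proof}

We can now define the quantities which enter the differential inequalities:
\begin{equation}\label{eq:defs}
\beta:=\la\psi,J\ra,\qquad\psi^\perp:=\psi-\beta J,\qquad z:=-\frac{2i\,e^{-i\gamma}\beta}{c_0\lambda},\qquad
h:=1+\Big\|\frac{\psi-\la\psi,\phi_\lambda\ra\phi_\lambda}{r+\lambda}\Big\| .
\end{equation}
They are continuous functions of $u(t)\in H^1_m$. Note that $|\beta|\simeq\lambda|z|$ and $|z|+h\lesssim1/\lambda$. Note also that
\[
\beta\phi_\lambda=\tfrac i2\,z\,e^{i\gamma}rQ_\lambda .
\]
By \eqref{eq:J}, both $\psi^\perp$ and $\psi-\beta\phi_\lambda$ differ from $\psi-\la\psi,\phi_\lambda\ra\phi_\lambda$ by $O(\lambda)$ in $L^2$. Therefore
\begin{equation}\label{eq:loc}
\Big\|\frac{\psi^\perp}{r+\lambda}\Big\|+\Big\|\frac{\psi-\frac i2ze^{i\gamma}rQ_\lambda}{r+\lambda}\Big\|\lesssim h,\qquad
\Big\|\frac{\psi}{r+\lambda}\Big\|\lesssim|z|+h .
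\end{equation}

\begin{lemma}\label{lem:modeq}
Uniformly in $r$,
\begin{equation}\label{eq:Phi}
\Phi=-(\Im z)(\alpha_\lambda+k)+O(h).
\end{equation}
Moreover,
\begin{equation}\label{eq:modeq}
\frac{\lambda'}{\lambda}=\Re z+O(h),\qquad\gamma'=k\Im z+O(h).
\end{equation}
\end{lemma}

\begin{proof}
In the integral defining $\Phi$, the contribution of $w$ is at most $\|w/r\|\|\psi\|\lesssim1$. In the contribution of $e^{i\gamma}Q_\lambda$ we can replace $\psi$ by $\frac i2ze^{i\gamma}rQ_\lambda$ at the cost $O(h)$, by \eqref{eq:decay} and \eqref{eq:loc}. Then \eqref{eq:alg} gives \eqref{eq:Phi}.

On the support of $Z_\lambda$ we have $r\simeq\lambda$ and $|\alpha-\alpha_\lambda|\lesssim\lambda$, and the $L^2$ norm of $w$ on this set is $O(\lambda)$. Differentiating $e^{-i\gamma}\la u,Z_\lambda\ra=Y$, we obtain
\begin{equation}\label{eq:diff}
-\frac{\lambda'}{\lambda}\big(X+O(\lambda)\big)+i\gamma'Y=e^{-i\gamma}\la\partial_tu,Z_\lambda\ra=-ie^{-i\gamma}\big(\la\psi,DZ_\lambda\ra+\la\Phi u,Z_\lambda\ra\big).
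\end{equation}
Replacing $\alpha$ by $\alpha_\lambda$ changes $DZ_\lambda$ by $O(1)$ in $L^2$. Using \eqref{eq:loc} and the identity $(-\partial_r-\alpha_Q/r)(rQ)=-2\Lambda Q$, we find
\[
e^{-i\gamma}\la\psi,DZ_\lambda\ra=-izX+O(h).
\]
Since $\|\Phi\|_{L^\infty}\lesssim1/\lambda$, \eqref{eq:Phi} and \eqref{eq:alg} give
\[
e^{-i\gamma}\la\Phi u,Z_\lambda\ra=-(\Im z)(X+kY)+O(h).
\]
So the right-hand side of \eqref{eq:diff} equals $-X\Re z+ikY\Im z+O(h)$. Taking real parts, we first get $|\lambda'/\lambda|\lesssim|z|+h\lesssim1/\lambda$. The term $O(\lambda)\lambda'/\lambda$ is therefore $O(1)$, and \eqref{eq:modeq} follows.
\end{proof}

\subsection{The energy of the bubble}
The next lemma bounds the exchange of energy between the bubble and the radiation.

\begin{lemma}\label{lem:beta}
There holds
\begin{equation}\label{eq:beta}
\big|\beta'-i(k-1)(\Im z)\beta\big|\lesssim|\beta|h+\lambda h^2 .
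\end{equation}
\end{lemma}

\begin{proof}
Since $\partial_r\log J=\alpha/r$, the second equation in \eqref{eq:eqs} gives
\[
\partial_tJ=(\Xi-c(t))J,\qquad\Xi:=\int_0^r\Im(\bar u\psi)\ud\rho,
\]
where $c(t)$ is such that $\la J,\partial_tJ\ra=0$. Using $AJ=0$ and $\la\psi^\perp,J\ra=0$, we obtain
\begin{equation}\label{eq:exact}
\beta'=-i\la\Phi\psi,J\ra+\la\psi,\partial_tJ\ra=-i\beta\la\Phi J,J\ra+\la\psi^\perp,(i\Phi+\Xi)J\ra .
\end{equation}
By \eqref{eq:J} and $\|\Phi\|_{L^\infty}\lesssim1/\lambda$, followed by \eqref{eq:Phi} and \eqref{eq:mean},
\[
\la\Phi J,J\ra=\la\Phi\phi_\lambda,\phi_\lambda\ra+O(1)=-(k-1)\Im z+O(h).
\]
It remains to bound the last term in \eqref{eq:exact} by $C\lambda h(|z|+h)$.

We have $\partial_r(i\Phi+\Xi)=-i\bar u\psi$. Because $\psi^\perp\perp J$, we may replace $i\Phi+\Xi$ by any primitive of $-i\bar u\psi$. We choose $\Theta_1+\Theta_2$, where
\[
\Theta_1:=i\int_r^\infty\big(e^{-i\gamma}Q_\lambda\psi+\beta\bar wJ\big)\ud\rho,\qquad\Theta_2:=-i\int_0^r\bar w\psi^\perp\ud\rho .
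\]

From \eqref{eq:J} we get $J\lesssim\lambda^{-1}(1+y)^{-7/4}$, hence $\|J\|_{L^2(\rho>r)}\lesssim(1+y)^{-3/4}$. The Cauchy--Schwarz inequality, \eqref{eq:decay}, \eqref{eq:w} and \eqref{eq:loc} then yield
\[
|\Theta_1|\lesssim(|z|+h)(1+y)^{-2}+|\beta|(1+y)^{-3/4}\lesssim(|z|+h)(1+y)^{-3/4}.
\]
Consequently
\[
|\la\psi^\perp,\Theta_1J\ra|\lesssim h\,\|(r+\lambda)\Theta_1J\|\lesssim h(|z|+h)\|(1+r/\lambda)^{-3/2}\|\lesssim\lambda h(|z|+h).
\]

For the second piece,
\[
|\Theta_2|\le\|w/\rho\|\,\|\psi^\perp\|_{L^2(\rho<r)}\lesssim\min\big((r+\lambda)h,1\big).
\]
Splitting the integral at $r=1$ and using \eqref{eq:J}, we get
\[
|\la\psi^\perp,\Theta_2J\ra|\lesssim h^2\|(r+\lambda)^2J\|_{L^2(r<1)}+\|J\|_{L^2(r>1)}\lesssim\lambda h^2 .\qedhere
\]
\end{proof}

We next show that $h$ is square integrable on each scale.

\begin{lemma}\label{lem:h}
There exist $\kappa_0\in(0,1)$ and $C_0>0$ with the following property. If $u$ is concentrated on a compact interval $I$ and $\int_I(1+|z|)\ud t\le\kappa_0$, then $\int_Ih^2\ud t\le C_0$.
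\end{lemma}

\begin{proof}
Let $g:=T_\lambda\psi$. By Lemma~\ref{lem:T},
\[
\|g\|_\cH\lesssim1,\qquad h=1+\|A_\lambda^*g/(r+\lambda)\|.
\]
We have $i\partial_t\psi=H_\lambda\psi+W\psi$ and $T_\lambda H_\lambda\psi=A_\lambda\psi=\wt H_\lambda g$. Hence
\[
i\partial_tg=\wt H_\lambda g+G,\qquad G:=T_\lambda(W\psi)+i\lambda'(\partial_\lambda T_\lambda)\psi .
\]
By Lemma~\ref{lem:T}, \eqref{eq:W}, \eqref{eq:loc} and \eqref{eq:modeq}, $\|G\|_\cH\lesssim|z|+h$.

Let $I=[t_1,t_2]$, and let $I'=[t_1,t']$ be the largest subinterval on which $\frac12\le\lambda/\lambda(t_1)\le2$. The function $h$ is continuous and $|I|\le\kappa_0$. Proposition~\ref{prop:smooth} gives
\[
\|h\|_{L^2(I')}\lesssim1+\int_{I'}(|z|+h)\ud t\lesssim1+\sqrt{\kappa_0}\,\|h\|_{L^2(I')} .
\]
For small $\kappa_0$ this implies $\|h\|_{L^2(I')}\lesssim1$. By \eqref{eq:modeq}, $\log\lambda$ then varies by $O(\sqrt{\kappa_0})$ on $I'$. So $I'=I$ if $\kappa_0$ is small enough.
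\end{proof}

\subsection{Differential inequalities and conclusion}
Let $\zeta:=\lambda e^{i\gamma/k}$. Differentiating the definition \eqref{eq:defs} of $z$ and using \eqref{eq:modeq} and \eqref{eq:beta}, we get
\[
z'=z\big(-ik\Im z-\Re z+i(k-1)\Im z\big)+O(|z|h+h^2).
\]
Thus
\begin{equation}\label{eq:ode}
\Big|\frac{\zeta'}{\zeta}-z\Big|\lesssim h,\qquad|z'+z^2|\lesssim|z|h+h^2 .
\end{equation}
Where $z\ne0$ we put $q:=1/z$ and $p:=z\zeta$, so that $\zeta=pq$. Then \eqref{eq:ode} gives
\begin{equation}\label{eq:pq}
|q'-1|\lesssim|q|h+|q|^2h^2,\qquad\Big|\frac{p'}{p}\Big|\lesssim h+|q|h^2 .
\end{equation}
Without the error terms, $\zeta$ would move with the constant velocity $p$.

Let $\kappa\in(0,\kappa_0]$ be a small constant, fixed in the next proof. We call a compact interval $I$ \emph{short} if $u$ is concentrated on $I$ and $\int_I(1+|z|)\ud t\le\kappa$.

\begin{lemma}\label{lem:step}
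There is $\delta_0\in(0,1)$ with the following property. Let $I$ be short, and assume that $\varrho:=1/\max_I|z|\le\delta_0$. Then $q(I)$ lies in a disc which does not contain $0$, we have $\varrho\le|q|\le\frac43\varrho$ on $I$, and
\begin{equation}\label{eq:step}
\int_I|q'-1|\ud t\lesssim\varrho^{3/2},\qquad\int_I\Big|\frac{p'}p\Big|\ud t\lesssim\varrho^{1/2}.
\end{equation}
If in addition $\int_I(1+|z|)\ud t\ge\kappa/2$, then $\Re q$ increases between the endpoints of $I$ by an amount $\simeq\varrho$.
\end{lemma}

\begin{proof}
By \eqref{eq:ode}, Lemma~\ref{lem:h} and $|I|\le\kappa$,
\[
\int_I|z'|\ud t\le(\kappa+C\sqrt\kappa)\varrho^{-1}+C,
\]
with $C$ independent of $\kappa$. We fix $\kappa$ so that $\kappa+C\sqrt\kappa\le\frac18$, and we take $\delta_0\le1/(8C)$. Then $z(I)$ lies in a disc of radius $\frac14\varrho^{-1}$ whose centre has modulus $\varrho^{-1}$. Inversion gives the claims on $q(I)$.

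It follows that $|I|\le\frac43\kappa\varrho$, so $\int_Ih\ud t\lesssim\varrho^{1/2}$. Now \eqref{eq:pq} implies \eqref{eq:step}.

Under the additional assumption we have $|I|\ge\frac14\kappa\varrho$. The increment of $\Re q$ is $|I|+O(\varrho^{3/2})$, which is $\simeq\varrho$ after decreasing $\delta_0$.
\end{proof}

\begin{proposition}\label{prop:line}
Let $0<\delta\le\delta_0$. Suppose that $u$ is concentrated on $[t_1,t_2]$, and that $z\ne0$ and $|q|\le\delta$ there. Then
\begin{equation}\label{eq:line}
\int_{t_1}^{t_2}|q'-1|\ud t\lesssim\delta^{3/2},\qquad\int_{t_1}^{t_2}\Big|\frac{p'}p\Big|\ud t\lesssim\delta^{1/2}.
\end{equation}
If $[t_1,t_2]$ is not short, the path $q$ is homotopic in $\bC\setminus\{0\}$, with fixed endpoints, to a path whose real part is strictly increasing.
\end{proposition}

\begin{proof}
For a short interval, \eqref{eq:line} follows from \eqref{eq:step}. Otherwise, divide $[t_1,t_2]$ into consecutive intervals $I_j=[s_j,s_{j+1}]$ with $\kappa/2\le\int_{I_j}(1+|z|)\ud t\le\kappa$. Let $\varrho_j\le\delta$ be the corresponding numbers in Lemma~\ref{lem:step}, and put $x_j:=\Re q(s_j)$.

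By that lemma, $x_{j+1}-x_j\simeq\varrho_j$ and $|x_j|+|x_{j+1}|\lesssim\varrho_j$. Hence
\[
\sum_j\varrho_j^{1/2}\lesssim\sum_j\int_{x_j}^{x_{j+1}}\frac{\ud x}{\sqrt{|x|}}\le\int_{-\delta}^{\delta}\frac{\ud x}{\sqrt{|x|}}=4\sqrt\delta .
\]
Summing \eqref{eq:step} over $j$ gives \eqref{eq:line}.

Each $q(I_j)$ lies in a disc which avoids $0$. So $q$ is homotopic to the polygonal line with vertices $q(s_j)$, along which the real part increases.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:speed}]
Take $L>M(u)+E(u)$. Since $\|u(t)\|_\cH\to\infty$, the solution is concentrated on some interval $[t_0,T_+)$. Let $\lambda$ and $\gamma$ be given by Lemma~\ref{lem:mod}. Then $\lambda(t)\to0$.

We claim that $\int_{t_0}^{T_+}|z|\ud t=\infty$. If not, Lemma~\ref{lem:h} gives $h\in L^2(t_0,T_+)$. By \eqref{eq:modeq}, $\log\lambda$ is then bounded, a contradiction.

We can therefore divide $[t_0,T_+)$ into infinitely many consecutive intervals $I_j$ with $\int_{I_j}(1+|z|)\ud t=\kappa$. Their lengths tend to $0$, so $\max_{I_j}|z|\to\infty$. By Lemma~\ref{lem:step}, $q$ is defined near $T_+$ and $q(t)\to0$.

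Let $\delta(t):=\sup_{t\le\tau<T_+}|q(\tau)|$. Applying Proposition~\ref{prop:line} on $[\tau,t_2]$ and letting $t_2\to T_+$, we get
\[
|q(\tau)+T_+-\tau|\lesssim\delta(t)^{3/2}\qquad\text{for }t\le\tau<T_+ .
\]
Thus $\delta(t)\le T_+-t+C\delta(t)^{3/2}$, so $\delta(t)\lesssim T_+-t$ near $T_+$. The second bound in \eqref{eq:line} shows that $p(t)$ has a limit $p^*\ne0$. Altogether,
\begin{equation}\label{eq:asym}
q(t)=t-T_++O\big((T_+-t)^{3/2}\big),\qquad p(t)=p^*\big(1+O(\sqrt{T_+-t})\big).
\end{equation}
Since $\lambda e^{i\gamma/k}=pq$ and $\gamma$ is continuous, this is \eqref{eq:speed}, with $-p^*=\ell e^{i\gamma^*/k}$. We also note that $|p|=2|\beta|/c_0$ and $|\beta|^2\le2E$, whence $\ell^2\le8E/c_0^2$.

By part (ii) of the theorem of \cite{KKO}, $u(t)\to u^*$ in $L^2(r>r_0)$ for every $r_0>0$. The same is then true of $w(t)$. By \eqref{eq:w}, $\|w(t)\|_{L^2(r<r_0)}\lesssim r_0$ uniformly in $t$. So $w(t)\to u^*$ in $L^2$. Together with \eqref{eq:speed} this gives the first limit in \eqref{eq:limit}. The second follows from $\|\partial_ru\|=\|Q'\|/\lambda+O(1)$.
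\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
After a time translation, $u$ is defined on $[1,\infty)$. Let $v$ be its image under \eqref{eq:pc}. It is an $H^1_m$ solution on $[-1,0)$.

If $v$ extends past $t=0$, then $v(t)$ has a limit $v^*$ in $L^2$, and we put $\iota:=0$. Otherwise we put $\iota:=1$ and apply Theorem~\ref{thm:speed}, calling $v^*$ the asymptotic profile. As $t\to0^-$, we have $\|(e^{ir^2/(4t)}-1)Q_{\ell|t|}\|\to0$ and $e^{it\Delta_m}v^*\to v^*$. So in both cases
\[
\lim_{t\to0^-}\big\|v(t)-\iota e^{i\gamma^*}e^{ir^2/(4t)}Q_{\ell|t|}-e^{it\Delta_m}v^*\big\|=0 ,
\]
with arbitrary $\ell$ and $\gamma^*$ when $\iota=0$.

The inverse of \eqref{eq:pc} is an isometry of $L^2$ at each time. It sends $e^{ir^2/(4t)}Q_{\ell|t|}$ to $Q_\ell$, and it sends $L^2$ solutions of $i\partial_tf+\Delta_mf=0$ to $L^2$ solutions of the same equation. The theorem follows with $\lambda_\infty=\ell$ and $\gamma_\infty=\gamma^*$.
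\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bounce}]
Take $L>M(u)+E(u)$ and put $t_1:=T_+-\delta$. The quantities attached to $v$ carry the subscript $v$. Suppose that $v(0)$ is close enough to $u(0)$. By continuous dependence and \eqref{eq:asym}, $v$ exists on $[0,t_1]$, is concentrated at $t_1$, and, for a suitable branch of $\gamma_v$,
\[
q_v(t_1)=-\delta+O(\delta^{3/2}),\qquad p_v(t_1)=p^*\big(1+O(\sqrt\delta)\big).
\]

Let $T_v$ be the maximal time of $v$. Consider $t\in[t_1,T_v)$ with $t\le T_++\delta$, such that $v$ is concentrated and $|q_v|\le2\delta$ on $[t_1,t]$. Proposition~\ref{prop:line} gives
\begin{equation}\label{eq:v}
q_v(t)=t-T_++O(\delta^{3/2}),\qquad p_v(t)=p^*\big(1+O(\sqrt\delta)\big).
\end{equation}
For small $\delta$ this implies $|q_v(t)|\le\frac32\delta$ and $\lambda_v(t)=|p_vq_v|\le2\ell\delta$, hence $\|v(t)\|_\cH>2R$. By continuity, \eqref{eq:v} holds for all $t\in[t_1,T_v)$ with $t\le T_++\delta$.

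If $T_v\le T_++\delta$, then \eqref{eq:asym} applies to $v$. So $q_v(t)\to0$ and $p_v(t)\to-\ell_ve^{i\gamma_v^*/k}$ as $t\to T_v$. Comparing with \eqref{eq:v}, we obtain (a).

If $T_v>T_++\delta$, the estimate of $\lambda_v$ in (b) follows from \eqref{eq:v}. The interval $[t_1,T_++\delta]$ is not short, since $|z_v|\ge1/(2\delta)$ on it. By Proposition~\ref{prop:line}, $q_v$ is homotopic in $\bC\setminus\{0\}$ to a path from $-\delta+O(\delta^{3/2})$ to $\delta+O(\delta^{3/2})$ which crosses the imaginary axis exactly once. The argument of $q_v$ therefore changes by $\pm\pi+O(\sqrt\delta)$. By \eqref{eq:line}, that of $p_v$ changes by $O(\sqrt\delta)$. Since $\gamma_v/k$ is a continuous argument of $p_vq_v$, we obtain (b).
\end{proof}

\appendix
\section{Local smoothing at the level of the energy}\label{sec:app}
We prove Proposition~\ref{prop:smooth}. A Morawetz identity tolerates a time-dependent potential, but it requires an $L^2$ bound, which $g$ does not satisfy. We first subtract a free wave, and then apply the identity to the difference.

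By scaling we may assume $\lambda_0=1$. Let $I=[t_1,t_2]$ and
\[
K:=\|g\|_{L^\infty(I;\cH)}+\|G\|_{L^1(I;\cH)} .
\]
All time norms are taken over $I$.

\subsection*{The free wave}
Let $g_0$ solve $i\partial_tg_0=-\Delta_mg_0+G$ with $g_0(t_1)=g(t_1)$, and put $B:=-\partial_r+m/r$. We claim that
\begin{equation}\label{eq:free}
\|g_0\|_{L^\infty\cH}+\|r^{-1}Bg_0\|_{L^2L^2}+\sup_{r>0}\Big(\|r^{-1}g_0(\cdot,r)\|_{L^2_t}+\|\partial_rg_0(\cdot,r)\|_{L^2_t}\Big)\lesssim K .
\end{equation}
By Duhamel's formula and Minkowski's inequality, it suffices to treat $G=0$. Let $\mathsf J_n$ be the Bessel function of order $n$. In terms of the Hankel transform,
\[
g_0=\int_0^\infty e^{-it\xi^2}\mathsf J_m(r\xi)f(\xi)\,\xi\ud\xi,\qquad
Bg_0=\int_0^\infty e^{-it\xi^2}\xi\,\mathsf J_{m+1}(r\xi)f(\xi)\,\xi\ud\xi,
\]
and $\|g_0(t)\|_\cH\simeq\|\xi f\|$. Plancherel's theorem in $t$ gives, for any $F\in L^2$,
\[
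\int_\bR\Big|\int_0^\infty e^{-it\xi^2}F(\xi)\,\xi\ud\xi\Big|^2\ud t=\pi\|F\|^2 .
\]
Since $m\ge1$, the functions $\mathsf J_m(x)/x$ and $\mathsf J_{m+1}(x)$ are bounded. Moreover $\int_0^\infty\mathsf J_{m+1}(x)^2x^{-1}\ud x<\infty$. These facts and $\partial_rg_0=mg_0/r-Bg_0$ prove \eqref{eq:free}.

\subsection*{The difference}
Let $\chi$ be smooth, with $\chi=0$ on $(0,1]$ and $\chi=1$ on $[2,\infty)$. The function $v:=g-\chi g_0$ satisfies $\|v\|_{L^\infty\cH}\lesssim K$ and
\[
i\partial_tv=\wt H_\lambda v+F_1+F_2,
\]
where
\[
F_1:=\frac{2(\alpha_\lambda+k)}{r^2}\chi g_0-2\chi'\partial_rg_0-(\Delta\chi)g_0,\qquad F_2:=(1-\chi)G .
\]
We have $0\le\alpha_\lambda+k\lesssim(1+r)^{-4}$. Hence, by \eqref{eq:free},
\begin{equation}\label{eq:F}
\|(1+r)^2F_1\|_{L^2L^2}+\|F_2\|_{L^1L^2}+\|v(t_1)\|\lesssim K .
\end{equation}
Since $v\in C(I;\cH)$, $v(t_1)\in L^2$ and $\partial_tv\in L^1(I;\cH^*+L^2)$, we have $v\in C(I;L^2\cap\cH)$. Put
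\[
N:=\Big\|\frac{|\partial_rv|+|v|/r}{1+r}\Big\|_{L^2L^2}<\infty .
\]
The identity $\frac{\mathrm d}{\mathrm dt}\|v\|^2=2\Im\la F_1+F_2,v\ra$ and \eqref{eq:F} give
\begin{equation}\label{eq:mass}
\|v\|_{L^\infty L^2}^2\lesssim K^2+KN .
\end{equation}

\subsection*{The Morawetz identity}
Let
\[
\sigma:=\frac r{1+r},\qquad\omega:=\sigma'+\frac\sigma r=\frac1{(1+r)^2}+\frac1{1+r},\qquad U:=\frac{k^2+1+2\alpha_\lambda}{r^2}.
\]
Then
\begin{equation}\label{eq:mor}
\begin{aligned}
\frac{\mathrm d}{\mathrm dt}\Im\la\sigma\partial_rv,v\ra={}&\int_0^\infty\Big(2\sigma'|\partial_rv|^2-\big(\sigma\partial_rU+\tfrac12\Delta\omega\big)|v|^2\Big)r\ud r\\
&+2\Re\la\sigma\partial_rv+\tfrac12\omega v,F_1+F_2\ra .
\end{aligned}
\end{equation}
For $v$ in the domain of $\wt H_1$ this is an integration by parts. In general, apply it to $(1+\epsilon\wt H_1)^{-1}v$ and let $\epsilon\to0$. This is allowed because $\wt H_\lambda-\wt H_1$ is a bounded potential, and because the time-integrated identity is continuous with respect to $v\in C(I;L^2\cap\cH)$ and to the source in $L^1L^2$.

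The function $r^2U$ is decreasing and at least $1$, so
\[
-\sigma\partial_rU\ge\frac2{r^2(1+r)} .
\]
On the other hand, $\Delta\omega\le4(1+r)^{-4}+(1+r)^{-3}$, which gives
\[
\tfrac12r^2(1+r)\Delta\omega\le\frac{2r^2}{(1+r)^3}+\frac{r^2}{2(1+r)^2}\le\frac8{27}+\frac12<1 .
\]
The first integrand in \eqref{eq:mor} is therefore at least
\[
\frac{2|\partial_rv|^2}{(1+r)^2}+\frac{|v|^2}{r^2(1+r)} .
\]
We integrate \eqref{eq:mor} over $I$. Using \eqref{eq:F}, the bound $\|v\|_{L^\infty\cH}\lesssim K$ and then \eqref{eq:mass}, we obtain
\[
N^2\lesssim K\|v\|_{L^\infty L^2}+KN+K^2\lesssim K^2+KN .
\]
Hence $N\lesssim K$.

Finally,
\[
A_\lambda^*g=A_\lambda^*v+\chi Bg_0-\chi'g_0-\chi(\alpha_\lambda+k)\frac{g_0}r .
\]
After division by $1+r$, the first term is bounded in $L^2L^2$ by $CN$, and the other three by $CK$ thanks to \eqref{eq:free}. This proves Proposition~\ref{prop:smooth}. \qed

\end{document}
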